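\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\title[On the rank of elementary amenable groups]{On the rank of elementary amenable contracting groups and finitely presented groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{quest}[thm]{Question}

\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Nb}{\mathbb{N}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\act}{\mathrm{act}}
\newcommand{\rev}{\mathrm{rev}}
\newcommand{\EA}{\mathrm{EG}}
\newcommand{\CK}{\omega_1^{\mathrm{CK}}}
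\newcommand{\Xt}{X^{*}}
\newcommand{\normal}{\trianglelefteq}
\newcommand{\grp}[1]{\langle #1 \rangle}

\begin{document}

\begin{abstract}
An elementary amenable group has an ordinal rank, which counts the steps needed to build it from finite and abelian groups. We show that the ranks of elementary amenable self-replicating contracting groups are cofinal in the Church--Kleene ordinal, and that no automata group reaches this ordinal. Elementary amenability of automata groups is moreover $\Pi^1_1$-complete. We deduce the same results for finitely presented groups. In contrast, a self-replicating automata group of polynomial activity is elementary amenable only if it is infinite cyclic or infinite dihedral.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Amenable groups were introduced by J. von Neumann, \cite{vN29}, who observed that finite groups and abelian groups are amenable and that amenability passes to subgroups, quotients, extensions, and directed unions. The groups whose amenability follows from these observations alone form the class $\EA$ of \textit{elementary amenable groups} of M. Day, \cite{Day57}. R. Grigorchuk showed that there are other amenable groups, first among groups generated by finite automata, \cite{G84}, and later among finitely presented groups, \cite{G98}.

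C. Chou, \cite{C80}, arranged $\EA$ in a transfinite hierarchy, so that each elementary amenable group receives an ordinal rank. A. Olshanskii and D. Osin, \cite{OO13}, proved that the ranks of finitely generated groups are unbounded among the countable ordinals. P. Wesolek and J. Williams, \cite{WW17}, proved that $\EA$ is coanalytic but not Borel in the space of marked groups. Both results concern uncountable families, and they say nothing about groups with a finite description. Concrete groups of infinite rank were found inside Thompson's group $F$ by M. Brin, \cite{Br05}, and C. Bleak, Brin, and J. Moore, \cite{BBM21}, obtained subgroups of $F$ with ranks cofinal in $\varepsilon_0$. See \cite{BDPR26} for a family of subgroups of Thompson's group $V$ in which the rank is finite.

Automata groups are a principal source of amenable groups. Amenability is known for automata of bounded activity, \cite{BKN10}, for automata of linear activity, \cite{AAV13}, and for contracting groups whose limit space has conformal dimension less than two, \cite{MNZ23}. K. Juschenko, B. Steinberg, and Wesolek, \cite{JSW17}, raised the problem of describing the elementary amenable members of such families, and they solved it for three classes of bounded automata groups. They proved, for instance, that an elementary amenable iterated monodromy group of a post-critically finite polynomial is virtually abelian. Their method plays self-replication against the rank, and in every case they treat the rank turns out to be very small. This leads to the general form of their problem.

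\begin{quest}\label{qu:main}
How large can the rank of an elementary amenable automata group be? Is there a criterion that recognizes these groups, at least in the self-replicating or contracting case?
\end{quest}

We answer both parts of Question~\ref{qu:main}, and we answer the same question for finitely presented groups.

\subsection{Contracting groups}
Every bounded automata group is contracting. The finitely generated self-replicating contracting groups are the iterated monodromy groups of their limit dynamical systems, \cite[Chapter 5]{N05}, so they form the natural enlargement of the class coming from polynomials.

An ordinal is \textbf{computable} if it is the order type of a computable well-ordering. The least ordinal that is not computable is the Church--Kleene ordinal $\CK$.

\begin{thm}[See Corollary~\ref{cor:contracting}]\label{thm:A}
For every computable ordinal $\alpha$, there is a self-replicating contracting automata group that is elementary amenable of rank at least $\alpha$. Conversely, the rank of every elementary amenable automata group is computable.
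\end{thm}

\begin{thm}[See Corollary~\ref{cor:contracting}]\label{thm:B}
The set of finite automata that generate elementary amenable groups is $\Pi^1_1$-complete. The reduction can be chosen to output only automata that generate self-replicating contracting groups.
\end{thm}

Thus recognizing elementary amenable contracting groups is exactly as hard as recognizing well-founded computable relations. The conjugacy and order problems for automata groups are undecidable, \cite{SV12,Gi18,BM20}, but they are no harder than the halting problem. A $\Pi^1_1$-complete set lies beyond the whole arithmetical and hyperarithmetical hierarchies.

\subsection{Finitely presented groups}
Contraction lets us pass from automata to finite presentations.

\begin{thm}[See Corollary~\ref{cor:fp}]\label{thm:C}
The ranks of the finitely presented elementary amenable groups form a cofinal subset of $\CK$. The set of finite presentations of elementary amenable groups is $\Pi^1_1$-complete.
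\end{thm}

We know of no earlier example of an elementary amenable group of infinite rank that is finitely presented or generated by a finite automaton. Theorems~\ref{thm:B} and~\ref{thm:C} also strengthen Grigorchuk's two existence theorems.

\begin{cor}[See Corollary~\ref{cor:no_criterion}]
Every hyperarithmetical property that holds for all finitely presented elementary amenable groups also holds for some finitely presented amenable group that is not elementary amenable. The same is true of self-replicating contracting automata groups.
\end{cor}

In particular, no arithmetical condition on growth, F\o lner functions, or finite quotients characterizes elementary amenability in either class.

\subsection{Groups of polynomial activity}
The activity of an automaton grows either polynomially or exponentially, \cite{Si00}. For self-replicating groups, the behavior above is confined to the exponential case.

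\begin{thm}[See Theorem~\ref{thm:polynomial}]\label{thm:D}
A self-replicating automata group of polynomial activity is infinite cyclic, infinite dihedral, or not elementary amenable.
\end{thm}

This extends the dichotomies of \cite{JSW17} for kneading automata groups and for self-replicating groups of abelian wreath type. We do not treat groups of polynomial activity that are not self-replicating.

\subsection{The construction}
From a relation $\Rightarrow$ on words, we build a contracting group with a three-generated subgroup $H_u$ for each word $u$. The word $u$ is stored as the slope of a line in $\Zb^2$, since contraction shortens vectors but need not destroy directions. Apart from some easily handled groups, the groups of sections of $H_u$ are governed by the $H_w$ with $u\Rightarrow w$. The decomposition of $H_u$ as an elementary amenable group is then forced to follow the relation.

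Several ingredients have precedents. Placing generators at points that drift apart is a device of L. Bartholdi and A. Erschler, \cite{BE14}; see also \cite{OO13,BZ21}. Automatic well-founded relations of large height are due to B. Khoussainov and M. Minnes, \cite{KM09}. We bound the rank from below by the strategy of \cite{JSW17}, and from above by an effective form of the decomposition in \cite{WW17}. Sources for the two embeddings that we use are given in Sections~\ref{sec:selfrep} and~\ref{sec:fp}.

\section{Preliminaries}
Groups act on the left, and $G_{(v)}$ is the stabilizer of a point $v$. Wreath products are restricted and permutational. The set $\Nb$ contains $0$.

\subsection{Automata groups}
Let $X$ be a finite set with at least two elements, and let $\Xt$ be the rooted tree of words over $X$. The \textbf{section} of $g\in\Aut(\Xt)$ at $v\in\Xt$ is defined by $g(vw)=g(v)g_v(w)$. Sections satisfy
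\[
g_{vw}=(g_v)_w\quad\text{and}\quad (gh)_v=g_{h(v)}h_v.
\]
We define automorphisms recursively, by giving their action on letters and their sections at letters.

A subset of $\Aut(\Xt)$ is \textbf{self-similar} if it contains the sections of its elements. An automorphism is \textbf{finite state} if it has finitely many sections. A \textbf{finite automaton} is a finite self-similar set, given by its table of permutations and sections, and an \textbf{automata group} is a group generated by a finite automaton. The word problem in automata groups is uniformly solvable. A self-similar group $G$ is \textbf{contracting} if there is a finite set $\mc N$ such that, for each $g\in G$, we have $g_v\in\mc N$ for all sufficiently long $v$.

For $H\leq\Aut(\Xt)$, the map $h\mapsto h_v$ is a homomorphism on $H_{(v)}$. Following \cite{JSW17}, we call its image the \textbf{group of sections} and denote it by $\sec_H(v)$. We use three elementary facts without comment. The groups of sections at two points of an $H$-orbit are conjugate. If $L\normal H$, then $\sec_L(v)\normal\sec_H(v)$. Lastly, $\sec_H(vw)=\sec_{\sec_H(v)}(w)$.

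A group $H$ is \textbf{weakly self-replicating} if $\sec_H(v)=H$ for all $v$. It is \textbf{self-replicating} if in addition it is self-similar and transitive on $X$. It is then transitive on every level $X^n$.

\subsection{Elementary amenable groups}
We use the hierarchy of \cite{Os02}, as in \cite{JSW17}. The class $\EA_0$ consists of the finite groups and the abelian groups. The class $\EA_{\alpha+1}$ consists of the $\EA_\alpha$-by-$\EA_0$ groups and the direct limits of groups in $\EA_\alpha$. At limit ordinals we take unions. The union of all these classes is $\EA$, and the \textbf{rank} $\rk(G)$ is the least $\alpha$ with $G\in\EA_\alpha$.

\begin{prop}[{\cite{Os02}; see \cite[Section 2.3]{JSW17}}]\label{prop:rank}
Let $G$ be elementary amenable.
\begin{enumerate}
\item Subgroups and quotients of $G$ have rank at most $\rk(G)$.
\item If $G$ is finitely generated, then there is $L\normal G$ such that $G/L$ is finite or abelian, and either $L=\{1\}$ or $\rk(L)<\rk(G)$.
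\end{enumerate}
\end{prop}

\subsection{Computable ordinals}
A binary relation $\succ$ is \textbf{well-founded} if there is no infinite sequence $m_0\succ m_1\succ\cdots$. In that case we put $\hgt(m):=\sup\{\hgt(n)+1\mid m\succ n\}$ and $\hgt(\succ):=\sup_m\hgt(m)$. Every computable ordinal is the height of a computable relation on $\Nb$.

A subset of $\Nb$ is $\Pi^1_1$ if it is defined by an arithmetical formula preceded by a universal quantifier over subsets of $\Nb$. It is \textbf{$\Pi^1_1$-complete} if moreover every $\Pi^1_1$ set is its preimage under some computable function. A set is \textbf{hyperarithmetical} if it and its complement are both $\Pi^1_1$. Arithmetical sets are hyperarithmetical, and $\Pi^1_1$-complete sets are not. We need two classical theorems.

\begin{thm}[{Kleene; see \cite[Chapter 16]{R67}}]\label{thm:kleene}
The set of indices of well-founded computably enumerable binary relations on $\Nb$ is $\Pi^1_1$-complete.
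\end{thm}

\begin{thm}[Spector, \cite{Sp61}]\label{thm:spector}
Let $\Phi$ be an inclusion-preserving operator on subsets of $\Nb$ such that the condition $n\in\Phi(S)$ is arithmetical in $n$ and $S$. Put $S_\beta:=\Phi(\bigcup_{\gamma<\beta}S_\gamma)$. Then the least fixed point of $\Phi$ is $\Pi^1_1$ and equals $\bigcup_{\beta<\CK}S_\beta$.
\end{thm}

\section{Technical results}

\subsection{An upper bound}

\begin{prop}\label{prop:upper}
Let $(G_e)_{e\in\Nb}$ list the groups given by finite presentations, or the groups given by finite automata. Then $\{e\mid G_e\in\EA\}$ is $\Pi^1_1$, and $\rk(G_e)<\CK$ whenever $G_e\in\EA$.
\end{prop}
\begin{proof}
For a finitely generated group $H$ and $k\geq1$, let $H_k$ be the intersection of the kernels of all homomorphisms $H\rightarrow\Sym(k)$, and put $D_k(H):=[H_k,H_k]$. The subgroup $H_k$ has finite index in $H$. Every normal subgroup of $H$ with finite or abelian quotient contains some $D_k(H)$.

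Code a finitely generated subgroup $H\leq G_e$ by $e$ and a finite tuple of words. The word problems of the $G_e$ are uniformly computably enumerable. It is therefore an arithmetical condition that a map from the generators of $H$ to $\Sym(k)$ extends to a homomorphism, and so is membership in $D_k(H)$. For a set $S$ of codes, let $\Phi(S)$ consist of the codes of those $H$ such that either $H$ is trivial or, for some $k$, every finite tuple of words representing elements of $D_k(H)$ has its code in $S$. Theorem~\ref{thm:spector} applies to $\Phi$.

By Proposition~\ref{prop:rank} and induction on the rank, every code of an elementary amenable group lies in the least fixed point of $\Phi$. Conversely, we claim that a group $H$ with a code in $S_\beta$ lies in $\EA_{3\cdot\beta+3}$. This is clear if $H$ is trivial. Otherwise, by induction, all finitely generated subgroups of some $D_k(H)$ lie in $\EA_{3\cdot\beta}$, and $H$ is obtained from them by one direct limit and two extensions. The claim follows. Since $3\cdot\beta+3$ is computable whenever $\beta$ is, Theorem~\ref{thm:spector} gives both assertions.
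\end{proof}

\subsection{Automatic relations}
Fix an integer $B\geq2$, put $\Sigma:=\{1,\dots,B-1\}$, and let $\Sigma^+$ be the set of non-empty words over $\Sigma$. For $u=u_1\dots u_k\in\Sigma^+$, we write $u^{\rev}:=u_k\dots u_1$ and $\val(u):=\sum_i u_iB^{i-1}$.

\begin{defn}
A \textbf{block} for $(u,v)\in\Sigma^+\times\Sigma^+$ is a word $(\epsilon_1,\eta_1)\dots(\epsilon_n,\eta_n)$ with $n>\max(|u|,|v|)$ such that
\[
\epsilon_1\dots\epsilon_n=u0^{n-|u|}\quad\text{and}\quad\eta_1\dots\eta_n=v0^{n-|v|}.
\]
A relation $R\subseteq\Sigma^+\times\Sigma^+$ is \textbf{automatic} if the set of all blocks for pairs in $R$ is a regular language. Given $R$, we write $u\Rightarrow w$ if $(u,w^{\rev})\in R$.
\end{defn}

Each pair has blocks of every sufficiently large length. The reversal appears because our groups will read numbers from the least significant digit and write them from the most significant digit. The next lemma is a variant of a construction in \cite{KM09}.

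\begin{lem}\label{lem:automatic}
From an index of a computably enumerable relation $\succ$ on $\Nb$, one can compute $B$, an automatic relation $R$, and words $u_m\in\Sigma^+$ for $m\in\Nb$ such that the following hold:
\begin{enumerate}
\item $\Rightarrow$ is well-founded if and only if $\succ$ is.
\item If $m\succ n$, then there is a $\Rightarrow$-path of positive even length from $u_m$ to $u_n$.
\item For each $m$, there is $v$ with $v\Rightarrow u_m$.
\end{enumerate}
\end{lem}
\begin{proof}
Take a deterministic one-tape Turing machine that receives $m$ and $n$ in unary on two tracks and halts exactly when $m\succ n$. Over a suitable alphabet $\Sigma_0$, we use two disjoint kinds of words. The first are the words $u_m:=1^{m+1}$. The second encode triples $(C,n,k)$ on three tracks, where $C$ is a configuration of the machine and $n$ and $k$ are written in unary. Let $R_0$ consist of the following steps:
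\begin{enumerate}[(a)]
\item from $u_m$ to $(C,n,k)$, where $n$ and $k$ are arbitrary and $C$ is the initial configuration on input $(m,n)$;
\item from $(C,n,k+1)$ to $(C',n,k)$, where $C'$ is the configuration following $C$;
\item from $(C,n,k)$ to $u_n$, where $C$ is a halting configuration.
\end{enumerate}
A finite automaton reading the two words in parallel can check each of these steps. The counter $k$ forces an infinite $R_0$-path to visit words of the first kind infinitely often, and consecutive such words $u_m$ and $u_n$ satisfy $m\succ n$. Conversely, $m\succ n$ gives an $R_0$-path from $u_m$ to $u_n$.

Let $\overline{\Sigma}_0$ be a disjoint copy of $\Sigma_0$, identify $\Sigma_0\sqcup\overline{\Sigma}_0$ with $\Sigma$ for a suitable $B$, and put
\[
R:=\{(u,\overline v)\mid (u,v)\in R_0\}\cup\{(\overline v,v)\mid v\in\Sigma_0^+\}.
\]
The arrows are $u\Rightarrow\overline v^{\,\rev}$ for $(u,v)\in R_0$ and $\overline v^{\,\rev}\Rightarrow v$ for $v\in\Sigma_0^+$. Each step of $R_0$ has thus been divided into two arrows, and the three claims follow.
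\end{proof}

\section{Contracting groups}\label{sec:contracting}
Throughout this section, $R$ is a non-empty automatic relation. We fix a complete deterministic finite automaton $\mc D$, with initial state $p_0$, that accepts the blocks for pairs in $R$. The state $p_0$ is not accepting, since blocks are non-empty.

\subsection{The generators}
The alphabet $X$ has letters of two kinds. A \textbf{digit letter} is a tuple $(p;\epsilon,\eta;d_1,d_2,d_3,d_4)$, where $p$ is a state of $\mc D$, $0\leq\epsilon,\eta<B$, and $0\leq d_i<r_i$ for the radices
\[
r_1=r_2=B,\qquad
r_3=\begin{cases}4&\text{if }\eta=0\\ 4B&\text{if }\eta\neq0,\end{cases}
\qquad r_4=4.
\]
An \textbf{end letter} is a pair $(p;i)$, where $p$ is an accepting state and $i\in\{0,1\}$. In both cases, we call $p$ the state of the letter. A digit letter has \textbf{mark} $0$ if $d_1=d_2=d_3=d_4=0$. For $j\in\{1,2\}$, it has \textbf{mark} $j$ if $(d_1,d_2,d_3)=(B-1,\epsilon,j)$.

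For each state $p$, we define automorphisms $t_p(\lambda)$ for $\lambda\in\Zb^4$ and $f_{j,p}$ for $j\in\{0,1,2\}$. The recursion uses the abbreviations
\[
t:=t_{p_0},\qquad \tau:=t(0,0,1,0),\qquad f:=f_{0,p_0}f_{1,p_0}f_{2,p_0}.
\]

\begin{enumerate}[(I)]
\item A letter whose state is not $p$ is fixed by $t_p(\lambda)$ and $f_{j,p}$, with trivial section.

\item Consider a digit letter $(p;\epsilon,\eta;d_1,\dots,d_4)$, and let $p'$ be the state that $\mc D$ reaches from $p$ on reading $(\epsilon,\eta)$. Write $d_i+\lambda_i=d_i'+r_ic_i$ with $0\leq d_i'<r_i$. The element $t_p(\lambda)$ replaces each $d_i$ with $d_i'$, and its section is
\[
t_{p'}(c_1,\,c_2,\,c_3,\,c_4+\eta c_3).
\]
The element $f_{j,p}$ fixes the letter. Its section is $f_{j,p'}$ if the letter has mark $j$ and is trivial otherwise.

\item On the end letters $(p;0)$ and $(p;1)$, with $\sigma$ the transposition of these two letters, the wreath recursions are
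\begin{gather*}
t_p(\lambda)=\bigl(t(-\lambda_3,\lambda_4,0,0),\ t(-\lambda_3,\lambda_4,0,0)\bigr),\\
f_{0,p}=(f,1),\qquad f_{1,p}=\sigma,\qquad f_{2,p}=\sigma(\tau,\tau^{-1}).
\end{gather*}
\end{enumerate}

Carries add under composition, so each $t_p$ is a homomorphism on $\Zb^4$. The three factors of $f$ have disjoint supports, and induction on the level shows that $f$ and all $f_{j,p}$ have trivial square. We regard $\Zb^2\leq\Zb^3\leq\Zb^4$ as spanned by the initial coordinates, and we put
\[
G_p:=\grp{t_p(\Zb^4),f_{0,p},f_{1,p},f_{2,p}}\quad\text{and}\quad K:=\grp{t(\Zb^3),f}\leq G_{p_0}.
\]
Let $N_p$ be the normal closure of the three elements $f_{j,p}$ in $G_p$. It is generated by their conjugates under $t_p(\Zb^4)$, and $G_p=N_p\,t_p(\Zb^4)$.

\begin{defn}
The group $G_R\leq\Aut(\Xt)$ is the group generated by all sections of $f$.
\end{defn}

A \textbf{run} from $p$ is a word of digit letters whose states are those visited by $\mc D$ when it starts at $p$ and reads the entries $(\epsilon,\eta)$. These entries form the \textbf{control word} of the run. A \textbf{complete word} from $p$ is a run from $p$ followed by an end letter whose state is the one that $\mc D$ has reached.

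The group $G_p$ permutes the runs from $p$ and preserves their control words, and $N_p$ fixes every such run. The sections of $G_p$ at a run lie in $G_{p'}$, where $p'$ is the state reached, and its sections at complete words lie in $K$. Its sections at a run followed by a letter with the wrong state are trivial.

The digits $d_i$ of a run, read with the least significant digit first, give a residue modulo the product of the corresponding radices $r_i$. We call it the \textbf{$i$-th value} of the run. For $i\leq3$, the element $t_p(\lambda)$ adds $\lambda_i$ to the $i$-th value. The same holds for $i=4$ when $\lambda_3=0$.

A non-empty run has mark $j$ if all its letters do. Consider the runs with a fixed control word of length $n$. Let $q_1,\dots,q_n$ be the successive values of $r_3$, and put
\[
Q:=q_1\cdots q_n\quad\text{and}\quad S:=\sum_{i=1}^nq_1\cdots q_{i-1}.
\]
A run with mark $j$ has third value $jS$ modulo $Q$. Since each $q_i\geq4$, we have $n\leq S\leq Q/3$. Hence,
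\begin{equation}\label{eq:far}
\text{the residues $0$, $S$, and $2S$ are at mutual distance at least $n$ in $\Zb/Q\Zb$.}
\end{equation}

\begin{lem}\label{lem:separation}
Let $E$ be a finite set of elements of the form $t_p(\lambda)^{-1}f_{j,p}t_p(\lambda)$. At every sufficiently long run from $p$, at most one element of $E$ has a non-trivial section.
\end{lem}
\begin{proof}
We first note that $t_p(0,0,0,e)$ commutes with $f_{1,p}$ and $f_{2,p}$. Along a run it changes only the digits $d_4$, which marks $1$ and $2$ ignore. At the end letters it acts as $(k,k)$ with $k\in t(\Zb^2)$, and such an element commutes with $\sigma$ and $\sigma(\tau,\tau^{-1})$.

Suppose that the elements of $E$ given by $(\lambda,j)$ and $(\mu,j')$ have non-trivial sections at a run $\omega$ of length $n$. Then $t_p(\lambda)\omega$ has mark $j$, and $t_p(\mu)\omega$ has mark $j'$. Assume that $n$ exceeds every $|\lambda_i-\mu_i|$. By \eqref{eq:far}, we have $j=j'$, and comparing the first three values gives $\lambda_i=\mu_i$ for $i\leq3$. If $j=0$, then comparing the fourth values gives $\lambda=\mu$. If $j\neq0$, then the two elements are equal by the first paragraph.
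\end{proof}

\subsection{Contraction}

\begin{prop}\label{prop:contracting}
The group $G_R$ is a contracting automata group, and it is generated by the first-level sections of its elements. An automaton generating $G_R$ can be computed from $\mc D$.
\end{prop}
\begin{proof}
Follow the sections of $t_p(\lambda)$ along a run. Each of the first three coordinates strictly decreases in absolute value until it lies in $\{-1,0,1\}$, where it stays. From then on, one step replaces the fourth coordinate $e$ by a number of absolute value at most $|e|/4+B+1$. The sections of $t_p(\lambda)$ at all sufficiently long runs therefore lie in the finite set
\[
\mc T:=\{t_{p'}(\mu)\mid p'\text{ is a state and }\max_i|\mu_i|\leq2B+2\}.
\]
Its section at a complete word lies in $t(\Zb^2)$, and elements of $t(\Zb^2)$ have trivial sections at complete words. It follows that each $t_p(\lambda)$ is finite state. Every section of $f$ or of an $f_{j,p}$ is $1$, $f$, some $f_{j',p'}$, or a section of $\tau^{\pm1}$. Thus all elements of the groups $G_p$ are finite state, and the recursion lists the sections of $f$ in finitely many steps.

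Take a run from $p_0$ with mark $0$ whose control word is accepted by $\mc D$, and follow it by the end letter with second entry $0$. The section of $f$ at this word is $f$. Every section of $f$ is therefore a first-level section of another one.

It remains to prove contraction. Let $\mc F$ consist of $1$ and all $f_{j,p}$, and let $\mc N$ be the set of all sections of elements of $\mc T\mc F\mc T\mc T\cup\{f\}$. This set is finite. Each first-level section of an element of $G_R$ lies in some $G_p$, so it suffices to show that every $g\in G_p$ has all its sufficiently deep sections in $\mc N$.

Write $g=h\,t_p(\lambda)$ with $h\in N_p$. By Lemma~\ref{lem:separation}, the section of $h$ at a long run is trivial or is the section of a single conjugate $t_p(\mu)^{-1}f_{j,p}t_p(\mu)$. So the sections of $g$ at long runs lie in $\mc T\mc F\mc T\mc T$. Since $g$ is finite state, there is one length $n$ beyond which this holds for every section of $g$.

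Next consider an element $k\in K$, written as
\[
k=t(\lambda^{(0)})\,f\,t(\lambda^{(1)})\cdots f\,t(\lambda^{(r)})\quad\text{with }\lambda^{(i)}\in\Zb^3.
\]
Taking the section at a complete word replaces each $f$ by $f$, $\tau^{\pm1}$, or $1$, and it replaces each $t(\lambda^{(i)})$ by an element of $t(\Zb^2)$. After two complete words, the factors $t(\lambda^{(i)})$ have become trivial. At that point, either the number of factors $f$ has dropped, or the section is $f^r\in\{1,f\}$. Along any sequence of $2r+2$ complete words, some section of $k$ thus lies in $\{1,f\}$. As $g$ is finite state, one value of $r$ serves for all sections of $g$ that lie in $K$.

If $g_v\neq1$, then $v$ is a concatenation of complete words followed by a run. When $v$ is long enough, either it contains at least $2r+3$ complete words or one of its runs is longer than $n$. In both cases the section of $g$ at a prefix of $v$ lies in $\mc N$, and hence so does $g_v$.
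\end{proof}

\subsection{Groups of sections}
There may be infinitely many complete words, and an unrestricted product of elementary amenable groups need not be elementary amenable. Lemma~\ref{lem:separation} removes this difficulty.

\begin{lem}\label{lem:criterion}
Let $H\leq G_p$. If $\sec_H(\gamma)$ is elementary amenable for every complete word $\gamma$ from $p$, then $H$ is elementary amenable.
\end{lem}
\begin{proof}
The quotient $H/(H\cap N_p)$ is abelian, so it suffices to show that every finitely generated $J\leq H\cap N_p$ is elementary amenable. By Lemma~\ref{lem:separation}, there is $n$ such that $|\sec_J(\omega)|\leq2$ for all runs $\omega$ of length $n$. Every word of length $n$ has a prefix that is a run of length $n$, a complete word, or a run followed by a letter with the wrong state. The groups of sections of $J$ at these finitely many prefixes are elementary amenable. The pointwise stabilizer of $X^n$ in $J$ embeds in their product and has finite index in $J$.
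\end{proof}

For $u\in\Sigma^+$, we define
\[
s_u:=t(-1,\val(u),0,0)\quad\text{and}\quad H_u:=\grp{s_u,\tau,f}\leq K.
\]

Fix an arrow $u'\Rightarrow w$ and a block of length $n$ for $(u',w^{\rev})$. Let $\Omega$ be the set of runs from $p_0$ with this control word, let $p$ be the state they reach, and let $o$ be the unique run in $\Omega$ with mark $0$. For $\omega\in\Omega$, the stabilizer $K_{(\omega)}$ acts on the two subtrees below $\omega(p;0)$ and $\omega(p;1)$. This gives a homomorphism
\[
\Theta_\omega:K_{(\omega)}\rightarrow\Sym(2)\ltimes K^2.
\]

\begin{lem}\label{lem:theta}
Let $\omega\in\Omega$ and $\lambda\in\Zb^3$.
\begin{enumerate}
\item The element $t(\lambda)$ fixes $\omega$ if and only if $B^n$ divides $\lambda_1$ and $\lambda_2$ and $Q$ divides $\lambda_3$. In that case, $\Theta_\omega(t(\lambda))=(s_w,s_w)^{\lambda_3/Q}$.
\item The element $\Theta_\omega(t(\lambda)^{-1}f\,t(\lambda))$ is $\sigma$ if $t(\lambda)\omega$ has mark $1$, is $\sigma(\tau,\tau^{-1})$ if $t(\lambda)\omega$ has mark $2$, and is trivial if $t(\lambda)\omega$ has no mark. Moreover, $\Theta_o(f)=(f,1)$.
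\item The $\grp{s_u,\tau}$-orbit of $o$ contains runs with marks $1$ and $2$ if $u=u'$, and it contains neither if $u\neq u'$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), the first three values show that the conditions are necessary. If $B^n$ divides $\lambda_1$ and $\lambda_2$, then $t(\lambda_1,\lambda_2,0,0)$ fixes $\omega$ and lies in the kernel of $\Theta_\omega$. It remains to compute with $\tau^Q$. Put $Q_i:=q_{i+1}\cdots q_n$, and define $\theta_0:=0$ and $\theta_i:=(q_i/4)\theta_{i-1}+\eta_i$. We claim that $\tau^Q$ fixes the first $i$ letters of $\omega$ and that its section there has vector $(0,0,Q_i,\theta_iQ_i)$. This holds for $i=0$. Suppose that it holds for $i-1$. Since $Q_{i-1}=q_iQ_i$ and $4$ divides $q_i$, the $i$-th letter is fixed, with carries $c_3=Q_i$ and $c_4=(q_i/4)\theta_{i-1}Q_i$. So $c_4+\eta_ic_3=\theta_iQ_i$, proving the claim. Now $\theta_i=B\theta_{i-1}+\eta_i$ when $\eta_i\neq0$, and $\theta_i=\theta_{i-1}$ otherwise. The non-zero $\eta_i$ spell $w^{\rev}$, so $\theta_n=\val(w)$. Rule (III) gives $\Theta_\omega(\tau^Q)=(s_w,s_w)$.

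For (2), the section of $f$ at a run in $\Omega$ is $f_{j,p}$ if the run has mark $j$ and is trivial if it has no mark. Conjugating $f$ by $t(\lambda)$ conjugates the action on the end letters by some $(k,k)$ with $k\in t(\Zb^2)$, and this element commutes with $\sigma$ and $\sigma(\tau,\tau^{-1})$.

For (3), the first three values of $s_u^k\tau^l(o)$ are $-k$, $k\val(u)$, and $l$. A run in $\Omega$ has mark $j\in\{1,2\}$ exactly when these values are $-1$, $\val(u')$, and $jS$. Such $k$ and $l$ exist if and only if $\val(u)\equiv\val(u')$ modulo $B^n$. This says that $u00\cdots$ and $u'00\cdots$ agree in their first $n$ digits. As $n>|u'|$ and $0\notin\Sigma$, it is equivalent to $u=u'$.
\end{proof}

\begin{lem}\label{lem:sections}
Let $u\in\Sigma^+$, and let $\gamma=\omega(p;i)$ with $\omega\in\Omega$.
\begin{enumerate}
\item $\sec_K(\gamma)$ is abelian or conjugate to a subgroup of $H_w$.
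\item $\sec_{\grp{s_u,f}}(\gamma)$ is abelian.
\item If $u\neq u'$, then $\sec_{H_u}(\gamma)$ is abelian or conjugate to a subgroup of $\grp{s_w,f}$.
\item If $u=u'$, then $\sec_{H_u}(o(p;0))=H_w$.
\end{enumerate}
\end{lem}
\begin{proof}
Each group in question has the form $H=\grp{t(\Lambda),f}$ with $\Lambda\leq\Zb^3$. Since $f$ fixes $\Omega$ pointwise, $H_{(\omega)}$ is generated by $t(\Lambda)_{(\omega)}$ and the conjugates $t(\lambda)^{-1}f\,t(\lambda)$ with $\lambda\in\Lambda$. If the orbit of $\omega$ does not contain $o$, then Lemma~\ref{lem:theta} gives $\Theta_\omega(H_{(\omega)})\leq\Sym(2)\ltimes t(\Zb^3)^2$, and $\sec_H(\gamma)$ is abelian.

Up to conjugacy, we may therefore assume that $\omega=o$. If $t(\lambda)o$ has mark $0$, then $t(\lambda)$ fixes $o$. So $\Theta_o(H_{(o)})$ is generated by $(f,1)$, a power of $(s_w,s_w)$, and those of $\sigma$ and $\sigma(\tau,\tau^{-1})$ whose marks occur in the orbit of $o$. This proves (1). For $H=\grp{s_u,f}$, all $\lambda\in\Lambda$ have $\lambda_3=0$, so only $(f,1)$ occurs, and (2) follows. Lemma~\ref{lem:theta}(3) gives (3). In case (4), the generators are $(f,1)$, $(s_w,s_w)$, $\sigma$, and $\sigma(\tau,\tau^{-1})$. The product of the last two is $(\tau,\tau^{-1})$, so the group of sections is $H_w$.
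\end{proof}

\subsection{Elementary amenable groups}
We now show that two arrows force a drop in rank.

\begin{lem}\label{lem:drop}
Suppose that $u\Rightarrow v\Rightarrow w$. If $H_u$ is elementary amenable, then so is $H_w$, and $\rk(H_w)<\rk(H_u)$.
\end{lem}
\begin{proof}
Take $L\normal H_u$ as in Proposition~\ref{prop:rank}(2). Since $H_u/L$ is finite or abelian, there is $k\geq1$ such that $g:=f\tau^{-k}f\tau^k$ lies in $L$.

Choose a block for $(u,v^{\rev})$ of length $n>k$, and use the notation above for this block. By Lemma~\ref{lem:theta}(3), there are $a_0,a_1,a_2\in\grp{s_u,\tau}$, with $a_0=1$, such that $a_j(o)$ has mark $j$. By \eqref{eq:far}, the runs $\tau^ka_j(o)$ have no mark. Lemma~\ref{lem:theta}(2) now shows that $\Theta_o$ sends the elements $a_j^{-1}ga_j\in L$ to $(f,1)$, $\sigma$, and $\sigma(\tau,\tau^{-1})$. For $\gamma:=o(p;0)$, the group $L':=\sec_L(\gamma)$ therefore contains $f$ and $\tau$. It is normal in $\sec_{H_u}(\gamma)=H_v$, so it also contains all conjugates of $f$ under $\grp{s_v,\tau}$.

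Now choose a block for $(v,w^{\rev})$, with data $o'$, $p'$, and $Q'$. Apply Lemma~\ref{lem:theta} to $\tau^{Q'}$ and to these conjugates of $f$. We see that $\Theta_{o'}(L'_{(o')})$ contains $(s_w,s_w)$, $(f,1)$, $\sigma$, and $\sigma(\tau,\tau^{-1})$. Hence $H_w\leq\sec_{L'}(o'(p';0))$, and $H_w$ is a quotient of a subgroup of $L$. Since $\tau\neq1$, the group $L$ is non-trivial. We conclude that $\rk(H_w)\leq\rk(L)<\rk(H_u)$.
\end{proof}

\begin{thm}\label{thm:GR}
The group $G_R$ contains $H_w$ for every arrow $u\Rightarrow w$. It is elementary amenable if and only if $\Rightarrow$ is well-founded.
\end{thm}
\begin{proof}
The element $\tau$ is a section of $f$. If $u\Rightarrow w$, then $s_w$ is a section of a power of $\tau$ by Lemma~\ref{lem:theta}(1). Thus $H_w\leq G_R$.

Suppose that $G_R$ is elementary amenable. An infinite path $w_0\Rightarrow w_1\Rightarrow\cdots$ would give $\rk(H_{w_1})>\rk(H_{w_3})>\cdots$ by Lemma~\ref{lem:drop}. So $\Rightarrow$ is well-founded.

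Conversely, suppose that $\Rightarrow$ is well-founded. We apply Lemma~\ref{lem:criterion} four times. First, every $\grp{s_u,f}$ is elementary amenable, by Lemma~\ref{lem:sections}(2). Second, by parts (1) and (3) of that lemma, each group of sections of $H_u$ at a complete word is abelian, embeds in some $\grp{s_w,f}$, or embeds in some $H_w$ with $u\Rightarrow w$. By induction along $\Rightarrow$, every $H_u$ is elementary amenable. Third, $K$ is elementary amenable, by Lemma~\ref{lem:sections}(1). Fourth, every $G_p$ is elementary amenable, since its sections at complete words lie in $K$. The finitely many groups $G_p$ have disjoint supports, and $G_R$ is a subgroup of their direct product.
\end{proof}

\section{Self-replicating groups}\label{sec:selfrep}
The group $G_R$ is not transitive on $X$. To make it self-replicating, we attach it to one ray of the binary odometer. For trivial $G$, the construction below gives an action of a lamplighter group of the kind studied by Bartholdi and S. Sidki in \cite{BS20}.

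Let $G\leq\Aut(\Xt)$ be self-similar, and identify $X$ with a cyclic group $C$. Over the alphabet $\{0,1\}\times X$, we define automorphisms $a$ and $b(g,c)$, for $g\in G$ and $c\in C$, by
\begin{align*}
a((0,x)v)&:=(1,x)v, & b(g,c)((0,x)v)&:=(0,g(x))\,b(g_x,c)(v),\\
a((1,x)v)&:=(0,x)a(v), & b(g,c)((1,x)v)&:=(1,x+c)v.
\end{align*}
The map $b$ is an injective homomorphism on $G\times C$. Let $P$ be its image, and put $G^+:=\grp{a,P}$.

\begin{prop}\label{prop:plus}
Suppose that $G$ is a contracting automata group generated by the first-level sections of its elements. Then $G^+$ is a self-replicating contracting automata group that contains a copy of $G$. It is elementary amenable if and only if $G$ is.
\end{prop}
\begin{proof}
An automaton for $G$ visibly gives one for $G^+$. The element $a$ sends $(0,x)$ to $(1,x)$, and $b(1,c)$ sends $(1,x)$ to $(1,x+c)$, both with trivial section. So any letter can be sent to any other by an element with trivial section there. It follows that $G^+$ is transitive on letters and that its group of sections at any letter contains all first-level sections of all its elements. These include $a$ and every $b(g_x,c)$, so they generate $G^+$. Hence $G^+$ is self-replicating.

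Put $M_k:=\grp{a^{-j}Pa^j\mid |j|\leq k}$. The union $M$ of the $M_k$ is normal in $G^+$, and $G^+=M\grp a$. Take $n$ with $2^n>2k$. The first coordinates of a word of length $n$ spell a number $\xi$ modulo $2^n$, to which $a$ adds $1$ and which $M$ preserves. An element of $a^{-j}Pa^j$ has trivial section at this word unless $\xi+j\equiv0$, and this happens for at most one $j$ with $|j|\leq k$. For that $j$, the section lies in $a^{-e}Pa^{e}$, where $a^e$ is the section of $a^j$. Here $e\in\{-1,0,1\}$ depends only on $\xi$. All sections of $M_k$ at words with a given $\xi$ therefore lie in a single group $a^{-e}Pa^e$.

The stabilizer of level $n$ in $M_k$ thus embeds in a finite power of $G\times C$. If $G$ is elementary amenable, then so are $M_k$, $M$, and $G^+$. The converse is clear.

Finally, the sections of $a^j$ at deep levels lie in $\{1,a^{\pm1}\}$. So every element of $G^+$ has, at some level, all its sections of the form $a^ib(g,c)a^j$ with $|i|,|j|\leq2$. Further sections keep this form, with $g$ replaced by one of its sections or by $1$. Since $G$ is contracting, so is $G^+$.
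\end{proof}

\begin{thm}\label{thm:main}
From an index of a computably enumerable relation $\succ$ on $\Nb$, one can compute a finite automaton that generates a self-replicating contracting group $G$ with the following properties:
\begin{enumerate}
\item $G$ is elementary amenable if and only if $\succ$ is well-founded.
\item If $\succ$ is well-founded, then $\rk(G)\geq\hgt(\succ)$.
\end{enumerate}
\end{thm}
\begin{proof}
Take $R$ and the words $u_m$ from Lemma~\ref{lem:automatic}, and put $G:=G_R^+$. Propositions~\ref{prop:contracting} and~\ref{prop:plus} and Theorem~\ref{thm:GR} give everything except (2). Suppose that $\succ$ is well-founded. Each $H_{u_m}$ embeds in $G$, and $m\succ n$ implies $\rk(H_{u_m})>\rk(H_{u_n})$ by Lemma~\ref{lem:drop}. By induction, $\rk(H_{u_m})\geq\hgt(m)$ for all $m$, and (2) follows.
\end{proof}

Combining this with Theorem~\ref{thm:kleene} and Proposition~\ref{prop:upper} yields Theorems~\ref{thm:A} and~\ref{thm:B}.

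\begin{cor}\label{cor:contracting}
Every elementary amenable automata group has rank below $\CK$, and the ranks of the self-replicating contracting ones are cofinal in $\CK$. The set of finite automata that generate elementary amenable groups is $\Pi^1_1$-complete, by a reduction whose outputs generate self-replicating contracting groups.
\end{cor}

\section{Finitely presented groups}\label{sec:fp}
As in \cite{G98}, we obtain finite presentations by forming an ascending HNN extension. The embedding is only a tool for us, and it is assembled from known parts: the finitely presented cover of a contracting group from \cite[Section 2.13]{N05}, and the two theorems below.

Put $Y:=\{1,2,3\}\times\Nb$. The \textbf{Houghton group} $\mc H$ consists of the permutations of $Y$ that, outside a finite set, act on each ray $\{i\}\times\Nb$ by a translation of that ray. It is an extension of the group of finitary permutations by $\Zb^2$, so it is elementary amenable. It acts $2$-transitively on $Y$, and its point stabilizers are isomorphic to $\mc H$.

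\begin{thm}[Brown, \cite{B87}]\label{thm:brown}
The group $\mc H$ is finitely presented.
\end{thm}

\begin{thm}[Cornulier, \cite{Co06}]\label{thm:cornulier}
Let $A$ and $H$ be finitely presented groups. If $H$ acts on a set $Y$ with finitely generated point stabilizers and finitely many orbits on $Y^2$, then $A\wr_YH$ is finitely presented.
\end{thm}

For $A\wr_Y\mc H$, the presentation is explicit. Fix $y\in Y$ and $h\in\mc H$ with $h(y)\neq y$. To the free product $A*\mc H$, one adds the relations saying that $A$ commutes with $\mc H_{(y)}$ and with $hAh^{-1}$.

\begin{prop}\label{prop:fp}
From a finite automaton that generates a contracting group $G$, one can compute a finite presentation of an ascending HNN extension $\widehat G$ of $G\wr_Y\mc H$. The group $\widehat G$ contains $G$, and it is elementary amenable if and only if $G$ is.
\end{prop}
\begin{proof}
Say that $G\leq\Aut(\Xt)$. There are a finite, symmetric, self-similar set $\mc N\subseteq G$, containing $1$ and the given generators, and an integer $k\geq1$ such that $(gh)_v\in\mc N$ for all $g,h\in\mc N$ and $v\in X^k$. Since the word problem is solvable, such a pair can be found by search. Let $G_0$ be the group with generating set $\mc N$ whose relators are the words of length at most three over $\mc N$ that are trivial in $G$. The sections of such a word are again relators. The wreath recursion therefore defines a homomorphism
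\[
\psi:G_0\rightarrow G_0\wr_X\Sym(X).
\]

Let $K_n$ be the kernel of the $n$-th iterate $G_0\rightarrow G_0\wr_{X^n}\Sym(X^n)$. We claim that $\bigcup_nK_n$ is the kernel of $G_0\rightarrow G$. Each $K_n$ acts trivially on $\Xt$. Conversely, the sections at level $k$ of a word of length $l$ are equal in $G_0$ to words of length at most $\lceil l/2\rceil$. At a deep enough level, they are thus equal to single generators. If the word is trivial in $G$, then these generators are trivial in $G$ and hence in $G_0$. This proves the claim.

Identify $X$ with $\{0,\dots,|X|-1\}$, and identify $Y\times X$ with $Y$ by the bijection $((i,n),x)\mapsto(i,|X|n+x)$. The group $\Sym(X)\wr_Y\mc H$ acts faithfully on $Y\times X$, and under this identification it becomes a subgroup of $\mc H$. For every group $A$, we obtain an embedding, natural in $A$,
\[
(A\wr_X\Sym(X))\wr_Y\mc H=A\wr_{Y\times X}(\Sym(X)\wr_Y\mc H)\hookrightarrow A\wr_Y\mc H.
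\]
Applying $\psi$ in each coordinate and then this embedding gives an endomorphism $\Psi$ of $W_0:=G_0\wr_Y\mc H$. By naturality, $\Psi^n$ is the $n$-th iterate of $\psi$ in each coordinate, followed by an embedding. Hence $\ker(\Psi^n)=\bigoplus_YK_n$. By the claim, the quotient of $W_0$ by $\bigcup_n\ker(\Psi^n)$ is $W:=G\wr_Y\mc H$, and $\Psi$ induces an injective endomorphism of $W$.

The group $W_0$ is finitely presented by Theorems~\ref{thm:brown} and~\ref{thm:cornulier}. So is
\[
\widehat G:=\grp{W_0,z\mid z^{-1}gz=\Psi(g)\text{ for each generator }g\text{ of }W_0}.
\]
Its presentation is computable, because elements of $\mc H$ have finite descriptions and words for the $\Psi(g)$ can be found by search. Every element of $\ker(\Psi^n)$ is trivial in $\widehat G$, so $\widehat G$ is the ascending HNN extension of $W$ along the induced endomorphism. It therefore contains $W$, and it is an extension of an increasing union of copies of $W$ by $\Zb$. The last assertion follows.
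\end{proof}

Applying Proposition~\ref{prop:fp} to the groups of Theorem~\ref{thm:main}, and using Theorem~\ref{thm:kleene} and Proposition~\ref{prop:upper} once more, we obtain Theorem~\ref{thm:C}.

\begin{cor}\label{cor:fp}
The ranks of the finitely presented elementary amenable groups form a cofinal subset of $\CK$. The set of finite presentations of elementary amenable groups is $\Pi^1_1$-complete.
\end{cor}

\begin{cor}\label{cor:no_criterion}
Let $\mc P$ be a hyperarithmetical set of finite presentations that contains all finite presentations of elementary amenable groups. Then $\mc P$ contains a presentation of an amenable group that is not elementary amenable. The same holds with automata generating self-replicating contracting groups in place of finite presentations.
\end{cor}
\begin{proof}
F\o lner's criterion is an arithmetical condition on a presentation or an automaton. The members of $\mc P$ that define amenable groups thus form a hyperarithmetical set. This set contains the $\Pi^1_1$-complete set of members that define elementary amenable groups, so the inclusion is strict.
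\end{proof}

\section{Groups of polynomial activity}
The \textbf{activity} of $g\in\Aut(\Xt)$ is the sequence $\act_n(g):=|\{v\in X^n\mid g_v\neq1\}|$. An automata group has \textbf{polynomial activity} if the activity of each of its elements is bounded by a polynomial in $n$. We combine the following result with a volume estimate.

\begin{prop}[{\cite[Corollaries 4.4 and 4.5]{JSW17}}]\label{prop:JSW}
Let $G$ be a finitely generated, elementary amenable, self-replicating group that is not virtually abelian.
\begin{enumerate}
\item There is a weakly self-replicating $M\normal G$ such that $G/M$ is finite or abelian and $\rk(M)+1=\rk(G)$.
\item If this $M$ has finite index, then there is a weakly self-replicating $A\normal G$ such that $G/A$ is virtually abelian and $\rk(A)+2=\rk(G)$.
\end{enumerate}
\end{prop}

\begin{lem}\label{lem:volume}
Let $G\leq\Aut(\Xt)$ be a self-replicating automata group of polynomial activity. If $M\normal G$ is weakly self-replicating and $G/M$ is virtually $\Zb^d$ with $d\geq1$, then $d=1$ and $M=\{1\}$.
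\end{lem}
\begin{proof}
Put $V:=G/M$. Fix a finite index subgroup $\Lambda\leq V$ that is free abelian with basis $e_1,\dots,e_d$, and give $\Lambda\otimes\Rb$ the Euclidean norm for which this basis is orthonormal. The orbits of $M$ on $X$ have a common size $m$. Since $M$ is weakly self-replicating, its orbits on $X^n$ have size $m^n$.

For $v\in X^n$, the image $V_v$ of $G_{(v)}$ in $V$ thus has index $(|X|/m)^n$. Taking sections at $v$ induces a surjection $\phi_v:V_v\rightarrow V$. The two groups have the same Hirsch length, so $\ker(\phi_v)$ is finite, and its order is at most $[V:\Lambda]$. The restriction of $\phi_v$ to $\Lambda_v:=\Lambda\cap\phi_v^{-1}(\Lambda)$ is injective and extends to a linear automorphism $T_v$ of $\Lambda\otimes\Rb$. We compute
\[
|\det T_v|=\frac{[V:\phi_v(\Lambda_v)]}{[V:\Lambda_v]}=\frac{1}{|\ker(\phi_v)|\,[V:V_v]}\geq\frac{1}{[V:\Lambda]}\left(\frac m{|X|}\right)^{n}.
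\]
By Hadamard's inequality, there is $c>0$, independent of $n$ and $v$, such that
\begin{equation}\label{eq:hadamard}
\sum_{i=1}^d\|T_ve_i\|\geq c\,(m/|X|)^{n/d}.
\end{equation}

Choose $g_i\in G$ that maps to $e_i$. Suppose that the cycle of $g_i$ through $v$ has length $l$ and contains $r$ vertices at which $g_i$ has a non-trivial section. Take $k\geq1$ with $kl\,e_i\in\Lambda_v$. The section $(g_i^{kl})_v$ is a product of $kr$ sections of $g_i$, and its image in $V$ is $kl\,T_ve_i$. The element $g_i$ is finite state, and $\Lambda$ is undistorted in $V$. Hence $\|T_ve_i\|\leq Cr/l$ for a constant $C$ independent of $n$ and $v$. Summing over $v$ and $i$ and using \eqref{eq:hadamard}, we obtain
\[
C\sum_{i=1}^d\act_n(g_i)\geq c\,|X|^n(m/|X|)^{n/d}=c\,\bigl(m|X|^{d-1}\bigr)^{n/d}.
\]
The left side is bounded by a polynomial, so $d=m=1$. The orbits of $M$ on every level are then trivial, and $M=\{1\}$.
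\end{proof}

\begin{thm}\label{thm:polynomial}
Let $G\leq\Aut(\Xt)$ be a self-replicating automata group of polynomial activity. If $G$ is elementary amenable, then $G$ is infinite cyclic or infinite dihedral.
\end{thm}
\begin{proof}
Suppose that $G$ is not virtually abelian. The group $M$ of Proposition~\ref{prop:JSW} is then non-trivial, so it has finite index by Lemma~\ref{lem:volume}. The group $A$ of that proposition has finite index for the same reason. This gives $\rk(G)\leq\rk(A)+1$, a contradiction.

Thus $G$ is virtually abelian. It is infinite, being transitive on every level, so Lemma~\ref{lem:volume} with $M=\{1\}$ shows that $G$ is virtually $\Zb$. There is then a finite $N\normal G$ such that $G/N$ is infinite cyclic or infinite dihedral. For $x\in X$, the section map $\phi_x:G_{(x)}\rightarrow G$ is onto and has finite kernel, so $\phi_x^{-1}(N)$ is a finite normal subgroup of $G_{(x)}$. Finite index subgroups of $G/N$ have no non-trivial finite normal subgroups, and hence $\phi_x^{-1}(N)\leq N$. Comparing orders gives $\phi_x^{-1}(N)=N$. So $N$ fixes every letter and contains all its sections, which forces $N=\{1\}$.
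\end{proof}

\section{Examples}

\subsection{A group of infinite rank}
Infinite rank requires no Turing machine. Take $B=2$ and $R:=\{(1^{k+1},1^k)\mid k\geq1\}$. The relation $\Rightarrow$ is well-founded and has paths of every finite length. By Lemma~\ref{lem:drop} and Theorem~\ref{thm:GR}, the contracting group $G_R$ is elementary amenable of infinite rank. So are the self-replicating group $G_R^+$ and the finitely presented group $\widehat{G_R}$. If we add the single pair $(1,1)$ to $R$, then none of the three groups is elementary amenable.

\subsection{The lamplighter group}
Apply the construction of Section~\ref{sec:selfrep} to the trivial group on a two-letter alphabet, and put $b:=b(1,c)$ with $c\neq0$. The conjugate $a^{-j}ba^j$ changes the second coordinate of at most one letter, whose position depends only on the first coordinates. These conjugates are therefore commuting involutions. They are independent, since among finitely many of them each has a non-trivial section at some word where the others have none. Hence $\grp{a,b}\simeq(\Zb/2\Zb)\wr\Zb$ is a self-replicating contracting group. This shows that Theorem~\ref{thm:polynomial} fails for exponential activity already among metabelian groups.

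\end{document}
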